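\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{pro}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{corol}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{exam}[theo]{Example}
\newtheorem{remark}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\R}{{\bf R}}
\newcommand{\Fp}{{\bf F}_p}

\begin{document}

\title[Cosmetic crossing changes and free Seifert surfaces]{Cosmetic crossing changes of knots with free Seifert surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the cosmetic crossing conjecture for every knot that bounds a free Seifert surface with non-singular Seifert matrix. These knots include the fibered knots, the homogeneous knots, and all knots whose canonical genus is half the degree of the Alexander polynomial.

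\smallskip
\noindent{\it Keywords:} crossing change, definite cobordism, free Seifert surface, homology product, pro-$p$ topology.

\smallskip
\noindent{\it Mathematics Subject Classification:} 57K10, 57K30, 57R58, 20E18.
\end{abstract}

\maketitle

\section{Introduction}

Can a crossing change leave the type of a knot unaltered for a non-obvious reason? Kalfagianni \cite{Kal} showed that this never happens for a fibered knot. In this paper we reach the same conclusion when the complement of a Seifert surface is a handlebody that is a product only at the level of rational homology.

Let $D\subset S^3$ be a disc whose interior meets a knot $K$ in two points of opposite sign. The curve $L=\partial D$ is called a crossing circle. Surgery on $L$ with coefficient $-1/q$, $q\neq 0$, performs a generalized crossing change of order $q$ on $K$; ordinary crossing changes are the case $q=\pm1$. The change is nugatory if $L$ bounds a disc disjoint from $K$. The cosmetic crossing conjecture \cite[Problem 1.58]{Kirby} predicts that an ordinary crossing change which preserves the isotopy class of $K$ is nugatory.

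Besides fibered knots \cite{Kal} (see also \cite{Rogers}), the conjecture is known for the unknot \cite{Gabai, ST}, for 2-bridge knots \cite{Torisu} and for genus one knots with non-trivial Alexander polynomial \cite{BFKP, Ito}. It also holds at crossings whose oriented resolution is a split link \cite{Wang}. Recently Lee \cite{Lee}, extending work of Lidman and Moore \cite{LM} and of Boninger \cite{Bon}, proved it for knots whose double branched cover is an L-space, and hence for alternating knots.

Recall that a Seifert surface is free if its exterior is a handlebody. Our main result is the following.

\begin{theo}\label{theo:main}
Suppose that $K$ bounds a free Seifert surface with non-singular Seifert matrix. Then every crossing change that preserves the isotopy class of $K$ is nugatory.
\end{theo}

A fiber is free and has unimodular Seifert matrix, so this contains the theorem of \cite{Kal}. In fact we prove a more general statement. We write $g(K)$ for the genus of $K$ and $\deg\Delta_K$ for the span of its Alexander polynomial.

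\begin{theo}\label{theo:general}
Suppose that $\deg\Delta_K=2g(K)$, and that some collection of disjoint minimal genus Seifert surfaces cuts the exterior of $K$ into handlebodies. If a generalized crossing change on $K$, of any order, produces a knot isotopic to $K$, then it is nugatory.
\end{theo}

The isotopy need not respect the orientation of the knot. The hypothesis can often be read off from one diagram.

\begin{corol}\label{corol:diagram}
The conclusion of Theorem \ref{theo:general} holds if $K$ has a diagram with $c$ crossings and $s$ Seifert circles such that $\deg\Delta_K=c-s+1$. In particular, it holds for all homogeneous knots.
\end{corol}

Here is the plan of the proof. Let $K'$ be the result of the crossing change. As in \cite{Kal}, a theorem of Gabai provides minimal genus Seifert surfaces of $K$ and $K'$ with a common exterior $X$, such that $L\subset\partial X$. Where \cite{Kal} uses a bound on the commutator length of Dehn twists, we glue the trace of the surgery to itself and show that $L$ dies in every finite $p$-group quotient of $\pi_1(X)$. This step is related to Lee's use of correction terms to show that the crossing arc lifts to a null-homologous knot in the double branched cover \cite{Lee}.

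If $X$ were a handlebody we would now be done. However, Gabai's surface need not be the free one, and $L$ may intersect the free surfaces of both knots. To deal with this we cut $X$ into handlebodies in two ways, one for each knot, and study how the two splittings intersect. A property of closed subgroups of free groups shows that $L$ can be pushed off one of the cutting surfaces. Repeating this, we trap $L$ in a handlebody.

Section 2 contains the four-dimensional argument, which applies to all knots. In Section 3 we collect properties of homology products, and in Section 4 we study their splittings into handlebodies. Theorem \ref{theo:general} is proved in Section 5. In Section 6 we deduce the other two statements and say what remains open.

All manifolds are smooth and oriented, and $p$ denotes an odd prime. A loop in a space is called {\em $p$-trivial} if it dies in every finite $p$-group quotient of the fundamental group.

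\section{Definite cobordisms and finite $p$-groups}

\subsection{Gluing a cobordism to itself}
We need the following two results.

\begin{theo}[Behrens--Golla, {\cite[Theorem 4.1]{BG}}]\label{theo:BG}
Let $W$ be a negative semidefinite cobordism from a closed connected 3-manifold $Y$ to itself, such that the incoming end induces an injection $H_1(Y;\Q)\to H_1(W;\Q)$. If a spin$^c$ structure $\mathfrak s$ on $W$ restricts to the same torsion spin$^c$ structure at both ends, then $c_1(\mathfrak s)^2+b_2^-(W)\leq0$.
\end{theo}

\begin{theo}[Elkies, \cite{Elkies}]\label{theo:Elkies}
A positive definite unimodular lattice of rank $r$ in which every characteristic vector has square at least $r$ is isomorphic to $\Z^r$.
\end{theo}

By a {\em definite self-cobordism} we mean a cobordism $W$ of signature $-N$, obtained by attaching $N$ two-handles to $Y\times I$, together with an orientation preserving diffeomorphism from its outgoing end to $Y$. The signature condition forces $H_2(W;\Q)\to H_2(W,Y;\Q)$ to be onto. Hence $W$ is negative semidefinite, and each end includes as an isomorphism on $H_1(\,\cdot\,;\Q)$.

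Glue copies $W_i$ of $W$, $i\in\Z$, to form $W_\infty$, where $W_i$ runs from $Y_{i-1}$ to $Y_i$. Let $V_i$ be the quotient of $H_2(W_i;\Q)$ by the radical of the intersection form, and let $V=\bigoplus V_i$. We reverse the sign of the form, so that it is positive definite on $V$. The group
$$C=H_2(W_\infty,Y_0;\Z)$$
is free abelian, with one generator for each handle, and $C\otimes\Q=V$. Let $\Lambda\subset C$ be the image of $H_2(W_\infty;\Z)$. The form is integral on $\Lambda$. The boundary map identifies $C/\Lambda$ with a finite subgroup of $H_1(Y_0)$ that contains the attaching circles of $W_1$. A {\em unit vector} is an element of $\Lambda$ of square $1$. Two unit vectors are either orthogonal or equal up to sign.

\begin{lem}\label{lem:unit}
The unit vectors span $V$.
\end{lem}

\begin{proof}
Let $T$ be the torsion subgroup of $H_1(Y)$ and let $m$ be a large multiple of $|T|!$. Glue the ends of $W_1\cup\dots\cup W_m$ to get a closed manifold $\overline W$. In the unimodular lattice $H_2(\overline W)/{\rm torsion}$, let $H$ be the primitive isotropic sublattice rationally spanned by $H_2(Y_0)$. Then $H^\perp$ consists of the classes whose intersection with $Y_0$ is torsion, and $\Lambda_m=H^\perp/H$ is a unimodular lattice of rank $mN$ in $V_1\oplus\dots\oplus V_m$.

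A lift of $\Lambda_m$ to $H^\perp$ is an orthogonal summand of the whole lattice. In the other summand $H$ is its own orthogonal complement, so it contains a characteristic vector of that summand. Thus each characteristic vector of $\Lambda_m$ lifts to a characteristic vector lying in $H^\perp$. This lift is dual to $c_1$ of a spin$^c$ structure that is torsion on $Y_0$. Cutting along $Y_0$ and applying Theorems \ref{theo:BG} and \ref{theo:Elkies}, we get $\Lambda_m\cong\Z^{mN}$.

Let $x\in H_2(\overline W)$ represent a vector of square $1$ in $\Lambda_m$. Its component in $V_i$ pairs integrally with $H_2(W_i)$, so the number of non-zero components is bounded independently of $m$. The classes $x\cap Y_i$ lie in $T$. As $m$ is large, there are indices $i<j\leq i+|T|$ such that $x\cap Y_i=x\cap Y_j$ and the components of $x$ in $V_{i+1},\dots,V_j$ vanish. Repeating $m/(j-i)$ times the part of $x$ between $Y_i$ and $Y_j$, we get a class $y\in H_2(\overline W)$ with all components zero and with $y\cap Y_i=x\cap Y_i$. So $x-y$ comes from $H_2(W_{i+1}\cup\dots\cup W_{i+m})$. Thus every vector of square $1$ in $\Lambda_m$ is obtained from a unit vector of $\Lambda$ by reducing indices modulo $m$.

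It follows that the shift has at least $N$ orbits on the set of pairs $\pm E$ of unit vectors. Choose $N$ orbits, and let $v_1,\dots,v_N$ be an orthonormal basis of $V_1\otimes\R$. Each orbit contributes $1$ to $\sum_{\pm E}\sum_k(v_k\cdot E)^2$, so this sum equals $N$. Hence Bessel's inequality is an equality for each $v_k$. So $V_1$, and therefore each $V_i$, lies in the span of the unit vectors.
\end{proof}

\begin{lem}\label{lem:tower}
If the attaching circles of a definite self-cobordism vanish in $H_1(Y;\Z_{(p)})$, then they are $p$-trivial in $Y$.
\end{lem}

\begin{proof}
The map $H_1(Y;\Z_{(p)})\to H_1(W;\Z_{(p)})$ is an isomorphism. So is the corresponding map at the outgoing end, being a surjection between isomorphic finitely generated modules. Thus $C/\Lambda$ has order prime to $p$, and $W_\infty$ has a regular cover with group $G=H_1(Y;\Fp)$. We mark the objects associated with this cover by a tilde. The gluing map lifts, and the signature is multiplicative for covers of closed manifolds, so $\widetilde W$ is a definite self-cobordism. We will show that $\widetilde C/\widetilde\Lambda$ has order prime to $p$. The lemma follows by iteration, since every finite regular $p$-cover of $Y$ is dominated by an iterated mod $p$ homology cover.

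The $\Z[G]$-module $\widetilde C$ is free, and the projection $\pi\colon\widetilde C\to C$ identifies $C$ with its coinvariants. We have $\pi(x)\cdot\pi(y)=\sum_{g\in G}x\cdot gy$. Let $E\in\widetilde\Lambda$ be a unit vector and let $G_E$ be the stabilizer of $\pm E$. Since $p$ is odd, $G_E$ fixes $E$. So $E=\sum_{g\in G_E}gy$ for some $y\in\widetilde C$, and
$$|G_E|=\pi(E)^2=|G_E|^2\,\pi(y)^2 .$$
As $\pi(y)^2\in\Z_{(p)}$, the group $G_E$ is trivial and $\pi(E)$ is a unit vector. By Lemma \ref{lem:unit} the vectors $\pi(E)$ span $V$, and so they generate the integral lattice $\Lambda$. Hence the group of coinvariants of $\widetilde C/\widetilde\Lambda$ is $C/\Lambda$. A $p$-group acting on a non-zero finite abelian $p$-group has non-zero coinvariants. So the $p$-part of $\widetilde C/\widetilde\Lambda$ is zero.
\end{proof}

\subsection{Cyclic branched covers}
Let $\Sigma_n(K)$ denote the $n$-fold cyclic branched cover of $K$.

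\begin{pro}\label{pro:branched}
Let $L$ be a crossing circle of any knot $K$. Suppose that $-1/q$ surgery on $L$, with $q>0$, produces a knot $K'$ isotopic to $K$. Then for all sufficiently large $n$ the lifts of $L$ are $p$-trivial in $\Sigma_n(K)$.
\end{pro}

\begin{proof}
Attach two-handles with framing $-1$ to $S^3\times I$ along $q$ unlinked parallel copies of $L$. Let $W$ be the $n$-fold cyclic cover of the result, branched along $K\times I$. Two copies of the base cobordism glue up to a closed manifold, in which the branch set is a torus with trivial normal bundle. By the signature formula for branched covers \cite{Hir}, $W$ has signature $-nq$. So $W$ is a definite self-cobordism of $\Sigma_n(K)$. By Lemma \ref{lem:tower} it is enough to show that its attaching circles are null-homologous.

The cores of the handles form a basis of $H_2(W_1,Y_0)=\Z[\Z/n]^q$. In terms of the Fourier transform $\hat x$, the form on this lattice is
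$$x\cdot x=\frac1n\sum_{\omega^n=1}\hat x(\omega)^*\,Q(\omega)\,\hat x(\omega).$$
Here $-Q(\omega)$ is the linking matrix of the framed copies of $L$ with coefficients twisted by $\omega$. The matrix $Q(\omega)$ is positive definite and does not depend on $n$. If $\Delta_K(\omega)\neq0$, then all entries of $I-Q(\omega)$ equal $\ell(\omega)$, where $\ell(t)\in\Q(t)$ is the equivariant self-linking number of $L$ in the infinite cyclic cover \cite{KY}. The usual surgery formula for the symmetrized Alexander polynomial reads $\Delta_{K'}=(1-q\ell)\Delta_K$, so $\ell=0$. Thus $Q(\omega)=I$ with at most $b=\deg\Delta_K$ exceptions. Writing $|x|$ for the Euclidean norm of an integer vector $x$, we obtain
$$x\cdot x\geq c|x|^2\qquad\text{and}\qquad x\cdot x\geq|x|^2-\frac bn|x|^4,$$
where $c>0$ is independent of $n$. So for large $n$, a non-zero $x$ with $x\cdot x\leq1$ is a core, up to sign, and satisfies $x\cdot x>1/2$. The same holds for the lattice $H_2(W_1,Y_1)$ of co-cores, whose form is given by the inverse matrices.

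Let $E$ be a unit vector. Its last non-zero component in $\bigoplus V_i$ lies in a lattice of cores, and its first non-zero component lies in a lattice of co-cores. Both have square greater than $1/2$, so they are the same component, and $\pm E$ is a core. By Lemma \ref{lem:unit} every core of $W_1$ belongs to $\Lambda$. This says that its attaching circle is null-homologous.
\end{proof}

\section{Properties of homology products}

We begin with three facts about pro-$p$ completions.

\begin{enumerate}
\item[(F1)] A map of connected finite complexes that is an isomorphism on $H_*(\,\cdot\,;\Fp)$ induces an isomorphism of the pro-$p$ completions of their fundamental groups \cite{Stallings}. We call such a map a {\em $p$-equivalence}.
\item[(F2)] Non-conjugate elements of a free group remain non-conjugate in some finite $p$-group quotient \cite[Proposition I.4.8]{LS}. In particular a free group embeds in its pro-$p$ completion.
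\item[(F3)] In a free group of finite rank with the pro-$p$ topology, the closure $\overline H$ of a finitely generated subgroup $H$ is a free factor of an open subgroup \cite{RZ}. Hence every homomorphism $\overline H\to\Z/p$ is continuous, and it is zero if it vanishes on $H$.
\end{enumerate}

\begin{defi}
A {\em $p$-product} of genus $g\geq1$ is a compact connected irreducible 3-manifold $M$, with a simple closed curve $\lambda$ dividing $\partial M$ into genus $g$ surfaces $R_-$ and $R_+$ whose inclusions are $p$-equivalences. A {\em level} is an embedded connected surface of genus $g$ bounded by $\lambda$, or by a parallel curve on $\partial M$. We allow a level to run along $\partial M$.
\end{defi}

Since $H_2(M)=0$, every closed surface in $M$ separates, and every level has a lower side containing $R_-$ and an upper side containing $R_+$.

Suppose that $\deg\Delta_K=2g(K)>0$ and that $p$ does not divide the leading coefficient of $\Delta_K$. Then the exterior of each minimal genus Seifert surface is a $p$-product, because its Seifert matrix is invertible modulo $p$ (compare \cite{GS}). So is a union of consecutive lifts of this exterior to the infinite cyclic cover.

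\begin{lem}\label{lem:level}
Let $(M,\lambda)$ be a $p$-product of genus $g$.
\begin{enumerate}
\item[(a)] A connected surface $G\subset M$ bounded by $\lambda$ has genus at least $g$. If the genus is $g$, then $G\to M$ is a $p$-equivalence.
\item[(b)] A loop on a level that is $p$-trivial in $M$ is null-homotopic on the level. In particular levels are incompressible. Loops on a level that are freely homotopic in $M$ are freely homotopic on the level.
\item[(c)] The region between two disjoint levels is a $p$-product, and its inclusion in $M$ is a $p$-equivalence.
\item[(d)] Suppose that two levels coincide along a subsurface, and that elsewhere one lies above the other. Let $M_0$ be a component of the closure of the region strictly between them. Then the top and the bottom of $M_0$ are connected, and their inclusions in $M_0$ are $p$-equivalences.
\end{enumerate}
\end{lem}

\begin{proof}
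Use $\Fp$ coefficients. We have $H^1(M,\lambda)=H^1(M)$, and $[G]=[R_-]$ in $H_2(M,\lambda)$. The cup product on $H^1(M,\lambda)$, evaluated on this class, is non-degenerate. So $H^1(M)\to H^1(G)$ is injective, which gives (a). Part (b) follows from (F1) and (F2). For a level $G$, the zero group $H_*(M,G)$ is the sum of the homology groups of the two sides relative to $G$. Applying this twice gives (c). For (d), push the levels apart, apply (c), and excise the product over the common subsurface.
\end{proof}

The next lemma will be needed only for crossing changes of order two.

\begin{lem}\label{lem:sides}
Let $L$ be a separating simple closed curve on $\partial M$ that is $p$-trivial in $M$. Let $u_1,u_2$ be loops on $\partial M$, based at a point of $L$ and lying on opposite sides of $L$. If $u_1u_2$ is $p$-trivial in $M$, then so is $u_1$.
\end{lem}

\begin{proof}
In a finite regular $p$-cover, the lifts of $L$ and of $u_1u_2$ are closed and $p$-trivial, hence rationally null-homologous. So their intersection numbers on the boundary vanish. A lift of $u_1u_2$ crosses the preimage of $L$ twice, at the two ends of the lift of $u_1$. These ends must therefore lie on the same lift of $L$, and so they coincide.
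\end{proof}

\section{Splittings into handlebodies}

\begin{defi}
A $p$-product is {\em layered} if some collection of disjoint levels cuts it into handlebodies.
\end{defi}

We show that this property does not depend on where a knot exterior is cut open. The proof uses double curve sums, as in \cite{ST2, Kak}. The statement is close in spirit to the invariance of guts proved by Agol and Zhang \cite{AZ}.

\begin{pro}\label{pro:layered}
In a layered $p$-product $M$, the region between any two disjoint levels is layered.
\end{pro}

\begin{proof}
It is enough to show that both sides of a level $G$ are layered. Let $R_-=H_0,H_1,\dots,H_n=R_+$ be levels, in increasing order, that cut $M$ into handlebodies. Isotope $G$ so that it meets them transversely in homotopically non-trivial circles. Let $G\vee H_i$ be the frontier of the set of points above both $G$ and $H_i$, and let $G\wedge H_i$ be the frontier of the set of points below both. Each of these surfaces has one boundary circle and no sphere components, and their Euler characteristics add up to $2(1-2g)$. By Lemma \ref{lem:level}(a), each consists of a level and possibly some tori. The tori are unions of annuli of $G$ and $H_i$.

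\smallskip
{\em Step 1: removing the tori.}
Consider the intersection circles in one unoriented free homotopy class. By Lemma \ref{lem:level}(b), they lie in an annulus $A_G\subset G$, and in one annulus $A_i\subset H_i$ for each $H_i$ that contains some of them. These annuli contain no other intersection circles. By the same lemma the circles are not homotopic to their inverses. So a regular neighborhood $N_0$ of the union of the annuli is the product of a circle and a surface. This surface is planar, because all tori in $M$ separate.

All but one of the tori of $\partial N_0$ bound regions $Q$ outside $N_0$ and disjoint from $\partial M$. Such a region has $H_1(Q;\Fp)=\Fp$, so the finite $p$-group quotients of $\pi_1(Q)$ are cyclic. Each component of $G\setminus N_0$ or $H_i\setminus N_0$ either meets $\partial M$ or has non-abelian fundamental group. By Lemma \ref{lem:level}(b) it cannot lie in $Q$. Thus $Q$ lies in one of the handlebodies. The circle fibers on $\partial Q$ are homotopically non-trivial, so $Q$ is a solid torus and they are not meridians. The union $N$ of $N_0$ with these solid tori is therefore Seifert fibered over a disc. The surfaces $G$ and $H_i$ meet $N$ in vertical annuli over arcs $e$ and $e_i$.

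For each $i$, the four ends of $e$ and $e_i$ are divided between $G\vee H_i$ and $G\wedge H_i$, each receiving an even number. The component of $G\setminus H_i$ or $H_i\setminus G$ that contains such an end is not an annulus between two intersection circles. So if one of the two surfaces received all four ends, then its level would meet $N$ in two annuli that are not parallel on that level. This contradicts Lemma \ref{lem:level}(b). Hence each receives two ends. In other words, the boundary of the disc has a point above both $e$ and $e_i$, and a point below both.

Apply this to the highest and the lowest $e_i$. We can then identify the disc with a square so that all the arcs run from the left side to the right side, $e$ is horizontal, and the cone points have distinct abscissae. Choose disjoint graphs of functions $e_i'$, transverse to $e$, such that $e_i'$ has the same ends as $e_i$ and the same cone points below it. Some homeomorphism of the square, fixed on the boundary and near the cone points, takes each $e_i$ to $e_i'$. It lifts to a homeomorphism of $M$ supported in $N$, and we replace the $H_i$ by their images. The maximum and the minimum of two graphs are connected, so $N$ now contains none of our tori. Doing this for each homotopy class, we may assume that all $G\vee H_i$ and $G\wedge H_i$ are levels.

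\smallskip
{\em Step 2: the new layers.}
The levels $G\vee H_i$ increase from $G$ to $R_+$. Let $C_i$ be the part of $M$ above $G$ and between $H_{i-1}$ and $H_i$. Let $G_i$ be the part of $G$ above $H_i$, and let $H_i^-$ be the part of $H_i$ below $G$. After the levels are pushed apart, the region between $G\vee H_{i-1}$ and $G\vee H_i$ is $C_i\cup(G_i\times I)$, glued along neighborhoods of the circles $G\cap H_i$.

By Lemma \ref{lem:level}(d), applied to $H_i$ and $G\vee H_i$, the components of $G_i$ and $H_i^-$ are paired off, and paired components have the same Euler characteristic and corresponding boundary circles. Thus $G_i$ is homeomorphic to $H_i^-$ relative to $G\cap H_i$, and our region is homeomorphic to $C_i\cup(H_i^-\times I)$. This is the union of $C_i$ with a collar of $H_i$. It lies in the handlebody between $H_{i-1}$ and $H_i$, and its frontier there is a level, which is incompressible. So it is irreducible with free fundamental group, and hence a handlebody. Thus the upper side of $G$ is layered. The levels $G\wedge H_i$ do the same for the lower side.
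\end{proof}

\section{Crossing changes and intersections of levels}

In this section we prove Theorem \ref{theo:general}. Let $K$ be as in that theorem, and let $L$ be a crossing circle on which $-1/q$ surgery gives a knot $K'$ isotopic to $K$. Exchanging $K$ and $K'$ if necessary, we take $q>0$. We fix an odd prime $p$ that does not divide the leading coefficient of $\Delta_K$.

\subsection{Preliminaries}
If $K\cup L$ is a split link, then the crossing change is nugatory. Otherwise, by \cite[Corollary 2.4]{Gabai} as applied in \cite[Section 5.2]{Kal}, there is a Seifert surface $S$ of $K$ with the following properties. It misses $L$ and meets the crossing disc in a single arc $\alpha$. Moreover, both $S$ and the surface $S'$ obtained from it by the crossing change have minimal genus $g=g(K)$.

We place $L=\partial(\alpha\times[-1,1])$ on the boundary of a product neighborhood $S\times[-1,1]$, and we let $X$ be the exterior of this neighborhood. Twisting the neighborhood $q$ times along the disc $\alpha\times[-1,1]$ takes $S$ to $S'$. So $X$ is also the exterior of $S'$. The two knots are parallel to curves $\lambda$ and $\lambda'$ on $\partial X$, which differ by $q$ Dehn twists along $L$. If $g=0$, then $X$ is a ball and there is nothing to prove, so let $g\geq1$.

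Both $(X,\lambda)$ and $(X,\lambda')$ are $p$-products, and both are layered. Indeed, a long segment of the infinite cyclic cover of $K$, bounded by lifts of one of the surfaces given in the hypothesis, is a layered $p$-product. It contains $(X,\lambda)$ as the region between two levels, so Proposition \ref{pro:layered} applies. The same argument works for $K'$.

\begin{lem}\label{lem:ptrivial}
The curve $L$ is $p$-trivial in $X$, and $\alpha$ separates $S$.
\end{lem}

\begin{proof}
Let $G$ be the quotient of $\pi_1(X)$ by a term of its lower $p$-central series. By (F1), the two push-offs of $S$ give two isomorphisms from the corresponding quotient of $\pi_1(S)$ to $G$. They differ by an automorphism $h$ of $G$. Let $n$ be a large multiple of the order of $h$. The knot group is an HNN extension of $\pi_1(X)$ with a meridian as stable letter, so it maps to $G\rtimes_h\Z/n$. This induces a homomorphism $\pi_1(\Sigma_n(K))\to G$ which takes a lift of $L$ to the class of $L$. That class is trivial by Proposition \ref{pro:branched}.

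In particular $L$ is zero in $H_1(X;\Fp)$. So no curve on $S$ links $L$ once, and $\alpha$ separates.
\end{proof}

Let $\Pi\subset\partial X$ be a regular neighborhood of $\lambda\cup L$. It is a four-holed sphere containing $\lambda'$. By Lemma \ref{lem:ptrivial}, its boundary circles are null-homologous in $X$.

\begin{defi}
A {\em block} is a submanifold $Z\subset X$, with $\Pi\subset\partial Z$, that is the region between two levels of $(X,\lambda)$ and also the region between two levels of $(X,\lambda')$. A level $F$ of $(Z,\lambda)$ is {\em reducing} if one of the two arcs into which $\partial F=\lambda$ cuts $L$ is homotopic into $F$, with its ends fixed. Reducing levels of $(Z,\lambda')$ are defined in the same way.
\end{defi}

For example, $X$ is a block. By Proposition \ref{pro:layered} every block is layered with respect to both curves. By Lemma \ref{lem:level}(c), $L$ is $p$-trivial in every block.

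\begin{lem}\label{lem:reduce}
If $F$ is a reducing level of $(Z,\lambda)$, then one of the two sides of $F$ in $Z$ is isotopic, as a region of $(X,\lambda)$, to a block contained in $Z$. The same holds for $\lambda'$.
\end{lem}

\begin{proof}
The sides of $F$ are $\pi_1$-injective, so the homotopy can be taken in the side that contains the arc. The loop theorem gives an embedded essential disc whose boundary lies in $F$ except that it may run once along the arc. It does run along the arc, since $F$ is incompressible. Boundary compression along this disc turns $F$ into a surface $F_0$ bounded by two circles of $\partial\Pi$. The part of $Z$ cut off by $F_0$ that contains $\Pi$ is a block. The level formed by $F_0$ and the adjacent half of $\Pi\setminus\lambda$ is isotopic to $F$.
\end{proof}

The main step is the following.

\begin{pro}\label{pro:key}
Let $Z$ be a block, and let $F$ and $F'$ be levels of $(Z,\lambda)$ and $(Z,\lambda')$, respectively. Suppose that the upper side of $F$ and the lower side of $F'$ are handlebodies. Then $F$ or $F'$ is reducing.
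\end{pro}

\subsection{Cutting and pasting}
Choose an annular neighborhood $A=\R/2\Z\times[0,2q]$ of $L$ in $\Pi$, with coordinates $(\theta,s)$, in which
$$L=\{s=q\},\qquad \lambda\cap A=\{\theta\in\Z\},\qquad\lambda'\cap A=\{\theta-s\in\Z\}.$$
The upper sides of $\lambda$ and $\lambda'$ are given by $0<\theta<1$ and $0<\theta-s<1$, respectively. Outside $A$ the two curves share two arcs, one at each end of $A$. We push $\lambda'$ off these arcs, keeping one intersection point on each. The curves then cross in $4q$ points,
$$v_j=(0,j)\quad(0\leq j\leq2q),\qquad v_j'=(1,j)\quad(0<j<2q).$$
The sign of a crossing is given by the parity of its index. There are $q+1$ regions $s_j^+$ of $\Pi$ above both curves, and $q+1$ regions $s_j^-$ below both. Their corners are as follows.
$$
\begin{array}{c|c|c|c}
 & j=0 & 0<j<q & j=q\\ \hline
s_j^+ & v_0,\ v_1' & v_{2j-1},\ v_{2j},\ v_{2j+1}',\ v_{2j}' & v_{2q-1},\ v_{2q}\\
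s_j^- & v_0,\ v_1 & v_{2j-1}',\ v_{2j}',\ v_{2j+1},\ v_{2j} & v_{2q-1}',\ v_{2q}
\end{array}
$$
Each of the four regions $s_0^\pm,s_q^\pm$ contains a circle of $\partial\Pi$. The other $2q-2$ regions are discs in $A$, which we call {\em squares}.

Isotope $F$ and $F'$, fixing their boundaries, so that they are properly embedded and transverse, and so that all circles of $F\cap F'$ are homotopically non-trivial. Each arc of $F\cap F'$ joins an even index to an odd index. Put $U^+=F\vee F'$ and $U^-=F\wedge F'$. The surface $U^\pm$ has one boundary circle for each region $s_j^\pm$, and it contains a copy of each arc of $F\cap F'$. Cap off the boundaries of the squares to get surfaces $\widehat U^\pm$. Then
\begin{equation}\label{eq:sum}
\chi(\widehat U^+)+\chi(\widehat U^-)=2(1-2g)+2(q-1)=2q-4g.
\end{equation}
Every sphere in $\widehat U^\pm$ contains a square, because no circle of $F\cap F'$ bounds a disc.

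Let $U_0^\pm$ and $U_q^\pm$ be the components of $\widehat U^\pm$ attached to $s_0^\pm$ and $s_q^\pm$; we call them the {\em main} components. Adding a pair of pants to $U_0^\pm\cup U_q^\pm$ gives a connected surface bounded by $\lambda$, which has genus at least $g$. If $U_0^\pm=U_q^\pm$, then a circle of $\partial\Pi$ is non-separating on this surface and zero in $H_1(Z;\Fp)$, so the genus is at least $g+1$ by Lemma \ref{lem:level}(a). Thus
\begin{equation}\label{eq:bound}
\chi(U_0^\pm\cup U_q^\pm)\leq
\begin{cases}2-2g&\text{if } U_0^\pm\neq U_q^\pm,\\ -2g&\text{if } U_0^\pm=U_q^\pm.\end{cases}
\end{equation}

\subsection{Ordinary crossing changes}
Here we prove Proposition \ref{pro:key} for $q=1$.

There are no squares. Besides the regions $s_j^\pm$, the sphere $\Pi$ has two quadrilateral regions. One of them, $Q_+$, is above $\lambda$ and below $\lambda'$. The other, $Q_-$, is below $\lambda$ and above $\lambda'$. The curve $L$ is the union of diagonals $\alpha_\pm\subset Q_\pm$, both running from $v_1$ to $v_1'$.

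By \eqref{eq:sum} and \eqref{eq:bound}, one of $U^\pm$ has two main components, of total Euler characteristic $2-2g$. The hypotheses are unchanged if we exchange $F$ with $F'$ and upper with lower, so we may assume that it is $U^-$. The two arcs of $F\cap F'$ are then an arc $\beta_0\subset U_0^-$ from $v_0$ to $v_1$, and an arc $\beta_1\subset U_1^-$ from $v_1'$ to $v_2$. The surfaces
$$R=U_0^-\cup Q_-\cup U_1^-,\qquad R'=U_0^-\cup Q_+\cup U_1^-$$
are levels of $(Z,\lambda)$ and $(Z,\lambda')$, respectively.

We base loops at $v_1$, and we let $\Gamma$ be the pro-$p$ completion of $\pi_1(Z)$. Loops based at $v_1'$ are transported along $\alpha_+$ or $\alpha_-$. Since $L$ is $p$-trivial, the two choices agree in $\Gamma$. By (F1), $\Gamma$ is also the completion of $\pi_1(R)=\pi_1(U_0^-)*\pi_1(U_1^-)$.

\smallskip
{\em Step 1: two closed subgroups.}
On one side of $\beta_i$ the surface $U_i^-$ runs along $F$, and on the other side it runs along $F'$. Let $J_i$ and $J_i'$ be the subgroups of $\pi_1(U_i^-)$ formed by the loops that do not cross $\beta_i$, and that begin and end on its $F$-side and on its $F'$-side, respectively. Let $\Gamma_F$ and $\Gamma_{F'}$ be the closures in $\Gamma$ of $J_0*J_1$ and $J_0'*J_1'$. We claim that
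\begin{equation}\label{eq:disjoint}
\Gamma_F\cap\Gamma_{F'}=1.
\end{equation}
If $\beta_i$ separates, then $\pi_1(U_i^-)=J_i*J_i'$. Otherwise $\pi_1(U_i^-)=J_i*\langle t_i\rangle$ and $J_i'=t_iJ_it_i^{-1}$. Map $\pi_1(R)$ to $\Z/p$ by killing all $J_i,J_i'$ and sending each $t_i$ to $1$. The kernel is open and has $J_0*J_0'*J_1*J_1'$ as a free factor. So it has a retraction onto $J_0*J_1$ that kills $J_0'*J_1'$. This retraction extends to the completion, and \eqref{eq:disjoint} follows.

\smallskip
{\em Step 2: two subsurfaces.}
The levels $R$ and $F$ coincide along a subsurface, and elsewhere $R$ is below $F$. Consider the component of the region between them that contains $Q_-$. Its bottom is the union of $Q_-$ with the two pieces of $F'$ in $U^-$ adjacent to $\beta_0$ and $\beta_1$. So the loops in its bottom belong to $J_0'*J_1'$. Its top is a connected subsurface $P\subset F$, whose boundary contains $\beta_0$ and $\beta_1$, and which lies above $F'$ near these arcs. Choose a path $u$ from $v_1$ to $v_1'$ through the interior of $P$. By Lemma \ref{lem:level}(d) and (F1), the fundamental groups of this component, of its top and of its bottom have the same closure in $\Gamma$. Hence
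\begin{equation}\label{eq:P}
\alpha_\pm u^{-1}\in\overline{\pi_1(P)}\subset\Gamma_{F'}.
\end{equation}

Let $B$ be the upper side of $F$, and let $P'$ be the component of $F'\cap B$ that contains $v_1$. One of its boundary circles consists of $\beta_0$, $\beta_1$ and two sides of $Q_+$. So $P'$ lies in the top of the component, containing $Q_+$, of the region between $R'$ and $F'$. The same argument now gives
\begin{equation}\label{eq:Pprime}
\pi_1(P')\subset\Gamma_F,\qquad \alpha_+w^{-1}\in\Gamma_F
\end{equation}
for every path $w$ in $P'$ from $v_1$ to $v_1'$.

\smallskip
{\em Step 3: a cover of the handlebody.}
The group $\pi_1(B)$ is free, and its pro-$p$ completion is $\Gamma$. Let $\overline H$ be the closure of $\pi_1(P)$ in $\pi_1(B)$, and let $\widetilde B\to B$ be the corresponding cover. Then $P$ lifts homeomorphically to a surface $\widetilde P\subset\partial\widetilde B$, containing lifts $\tilde v_1$ and $\tilde v_1'$ of $v_1$ and $v_1'$. The arc $\alpha_+$ lies on $\partial B$. By \eqref{eq:P} we have $\overline H\subset\Gamma_{F'}$, and the loop $\alpha_+u^{-1}$ lifts to a closed loop through $\tilde v_1$ and $\tilde v_1'$.

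Let $\widetilde P'$ be the component of the preimage of $P'$ that contains $\tilde v_1$. It is a properly embedded co-oriented surface, so intersection with it defines a homomorphism
$$\phi\colon\overline H\longrightarrow\Z/p.$$
By \eqref{eq:disjoint} and \eqref{eq:Pprime}, every loop in $\widetilde P'$ projects to a $p$-trivial loop. The interior of $P$ meets $F'$ only in circles, and these are not $p$-trivial by Lemma \ref{lem:level}(b). So $\widetilde P'$ misses the interior of $\widetilde P$, and $\phi$ vanishes on $\pi_1(P)$. By (F3), $\phi=0$.

The arc $\alpha_+$ lies below $F'$, while $u$ begins and ends above $F'$. Thus the lift of $\alpha_+u^{-1}$ crosses $\widetilde P'$ at $\tilde v_1$, and the only other point where it can meet $\widetilde P'$ is $\tilde v_1'$. Since $\phi=0$, we conclude that $\tilde v_1'\in\widetilde P'$. So there is a path $w$ in $P'$ from $v_1$ to $v_1'$ with $\alpha_+w^{-1}\in\overline H$. By \eqref{eq:disjoint} and \eqref{eq:Pprime} this loop is trivial in $\Gamma$, and by (F2) it is trivial in $\pi_1(B)$. Therefore $F'$ is reducing. \qed

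\subsection{Crossing changes of higher order}
Now let $q\geq2$. Each side of a square is an arc of one of $\lambda,\lambda'$ that joins the two strands of the other curve within $A$, and so it is parallel to half of $L$. To prove Proposition \ref{pro:key} it therefore suffices to find an arc of $F\cap F'$ that is homotopic, with its ends fixed, to a side of a square. Suppose that there is none. Then every sphere in $\widehat U^\pm$ contains at least two squares.

Let $k$ be the total number of these spheres, and let $\mu\leq4$ be the number of distinct main components. By \eqref{eq:sum} and \eqref{eq:bound},
\begin{equation}\label{eq:count}
\mu+k\geq q+2.
\end{equation}
Say that a region is {\em alone} if its component of $U^\pm$ has no other boundary circle. If $s_0^+$ is alone, then an arc joins $v_0$ to $v_1'$, and so $U_0^-$ contains the square $s_1^-$. In the same way, if any of $s_0^\pm,s_q^\pm$ is alone, then the main component with the same index and the opposite sign contains a square.

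Since $k\leq q-1$, we have $\mu\geq3$. By the last paragraph some main component contains a square, so $k\leq q-2$. Hence $\mu=4$ and $k=q-2$, and equality holds in \eqref{eq:bound}. At least one square lies in $U_0^+\cup U_0^-$ and at least one lies in $U_q^+\cup U_q^-$. So there is exactly one in each, and the remaining squares lie in the spheres, two in each sphere.

One of $s_0^\pm$ is alone, and by symmetry we may assume that it is $s_0^+$. Let $\epsilon$ be the arc from $v_0$ to $v_1'$. The only square of $U_0^-$ is $s_1^-$. Thus an arc $\beta$ joins $v_3$ to one of $v_2,v_2'$, and an arc $\beta'$ joins $v_1$ to the other. In $U^+$, the arc $\beta$ connects $s_1^+$ to $s_2^+$, and $\beta'$ joins adjacent corners of $s_1^+$.

If $q\geq3$, then $s_1^+$ and $s_2^+$ are both squares, so they cobound an annulus of $U^+$. The arc $\beta'$ misses the spanning arc $\beta$ of this annulus. So it is homotopic to a side of $s_1^+$, a contradiction.

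If $q=2$, then $s_1^+$ lies in $U_2^+$. So $s_2^-$ is alone, and an arc $\epsilon'$ runs from $v_3'$ to $v_4$. Push the caps slightly into $Z$. The region $Z'$ between $U_0^-\cup U_2^-$ and $U_0^+\cup U_2^+$ is then a block, up to isotopy. The curve $L$ separates $\partial Z'$ into a side containing $U_0^\pm$ and a side containing $U_2^\pm$. Let $\Gamma_0$ and $\Gamma_2$ be the images of their fundamental groups in the pro-$p$ completion $\Gamma$ of $\pi_1(Z)$. By Lemma \ref{lem:sides}, $\Gamma_0\cap\Gamma_2=1$.

A path $\delta$ with both ends in $A$ determines an element $[\delta]\in\Gamma$, since the core of $A$ is $p$-trivial. The copies of $\epsilon$ in $U_0^+$ and of $\epsilon'$ in $U_2^-$ show that $[\epsilon]\in\Gamma_0$ and $[\epsilon']\in\Gamma_2$. Following $\epsilon$, $\beta$ and $\epsilon^{-1}$ in $U_0^-$, and crossing the cap $s_1^-$ in between, gives $[\epsilon][\beta][\epsilon]^{-1}\in\Gamma_0$. Following $\beta$, the cap $s_1^+$ and $\epsilon'$ in $U_2^+$ gives $[\beta][\epsilon']\in\Gamma_2$. Hence $[\beta]=1$. The ends of $\beta$ are joined by a side of $s_1^-$, which forms with $\beta$ a $p$-trivial loop on $F$ or on $F'$. By Lemma \ref{lem:level}(b) this loop is null-homotopic, again a contradiction. \qed

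\subsection{Proof of Theorem \ref{theo:general}}
Let $Z$ be a block that is not a handlebody. Cut $(Z,\lambda)$ into handlebodies by as few levels as possible, and let $F$ be the highest of them. Do the same for $(Z,\lambda')$, and let $F'$ be the lowest level. By minimality, neither side of $F$ or of $F'$ is a product. By Proposition \ref{pro:key} and Lemma \ref{lem:reduce}, we obtain a smaller block by removing from $Z$ a region that is not a product with respect to one of $\lambda,\lambda'$.

Start with $Z=X$ and repeat. The tops and bottoms of the successive blocks can be pushed apart to give disjoint incompressible Seifert surfaces of $K$, and likewise of $K'$. By Kneser--Haken finiteness, only boundedly many of the regions between consecutive surfaces fail to be products. So the process stops, at a block $Z$ that is a handlebody.

The curve $L\subset\partial Z$ is $p$-trivial in $Z$, so it is null-homotopic in $Z$ by (F2). By Dehn's lemma it bounds a disc in $Z$, and this disc is disjoint from $K$. \qed

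\section{Consequences and remarks}

\begin{proof}[Proof of Theorem \ref{theo:main}]
If a Seifert surface of genus $g$ has non-singular Seifert matrix, then $\deg\Delta_K=2g$. Since $\deg\Delta_K\leq2g(K)$, the surface has minimal genus. If it is also free, Theorem \ref{theo:general} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corol:diagram}]
Seifert's algorithm produces a free surface with first Betti number $c-s+1$. When this number is $\deg\Delta_K$, the surface has minimal genus and Theorem \ref{theo:general} applies. Cromwell \cite{Cromwell} proved this equality for homogeneous diagrams, which include the alternating and the positive ones.
\end{proof}

\begin{exam}
Let $K$ be the pretzel knot $P(a_1,\dots,a_r)$, with $r$ and all $a_i$ odd. Its standard Seifert surface is free, and the Seifert matrix has determinant
$$\pm2^{-r}\Bigl(\prod(a_i+1)-\prod(a_i-1)\Bigr).$$
So Theorem \ref{theo:main} applies whenever the two products differ. The knot is not fibered unless the determinant is $\pm1$; for $P(3,3,3,-3,-3)$ it is $\pm4$. If all $|a_i|\geq3$ and each sign occurs at least twice, then the double branched cover has a horizontal foliation \cite{EHN} and is not an L-space \cite{OS}. This gives infinitely many knots to which neither \cite{Kal} nor \cite{Lee} applies.
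\end{exam}

\begin{remark}
One would like to prove the conjecture for every knot with $\deg\Delta_K=2g(K)$, and we have not been able to do so. Lemma \ref{lem:ptrivial} holds in that generality. Free groups are essential in two places: in Step 3 of Section 5.3, and in the last paragraph of the proof of Theorem \ref{theo:general}.
\end{remark}

\end{document}
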